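\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\half}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Holes of the zeta curve]{The curve of the Riemann zeta function on the critical line has no large holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ramachandra conjectured that the curve $t\mapsto\zeta(\frac12+it)$ is dense in the plane. We prove a coarse form of this conjecture, without any hypothesis. There is an absolute constant $C$ such that, for every $r>0$, the curve meets every path joining the circles $|z|=r$ and $|z|=Cr$. In particular, every non-zero complex number is a value of $\zeta(\frac12+it)$ up to a bounded positive real factor.
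\end{abstract}

\maketitle

{\small\noindent{\sc Keywords:} Riemann zeta-function, denseness conjecture, Gram points, local limit theorem}

\section{Introduction and statement of the main results}

Which parts of the complex plane does the curve $t\mapsto\zeta(\half+it)$ visit? Bohr and Courant \cite{BC} proved that the values of $\zeta(\sigma+it)$ are dense in $\C$ for each fixed $\sigma\in(\half,1]$. On the Riemann hypothesis this fails for $\sigma<\half$, by Garunk\v stis and Steuding \cite{GS}. In 1979 Ramachandra conjectured denseness for $\sigma=\half$, that is, that the limit set
$$
\cL=\bigcap_{T>0}\overline{\{\zeta(\half+it):t\ge T\}}
$$
is the whole plane. This is open; see Christ \cite{Christ} for an account. Kowalski and Nikeghbali \cite{KN} deduced it from strong conjectures on complex moments.

The classical results concern very large and very small values. By Selberg's central limit theorem \cite{Selberg}, almost all values are of one of these two kinds. Soundararajan \cite{Sound} showed that
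\begin{equation}\label{omega}
\max_{T\le t\le 2T}|\zeta(\half+it)|\ge\exp\bigg((1+o(1))\sqrt{\frac{\log T}{\log\log T}}\bigg).
\end{equation}
On longer intervals Bondarenko and Seip \cite{BS} found larger values, and Yang and Zhao \cite{YZ} treated the real part. Kalpokas, Korolev and Steuding \cite{KKS}, following \cite{KS}, asked in which directions large values lie, and obtained values of size $\gg(\log T)^{5/4}$ on each half-line from the origin. Small values on lines through the origin were studied by Kalpokas and \v Sarka \cite{KSa}. None of these results produces a non-zero point of $\cL$ on a given half-line.

We shall replace the half-line by a piece of it of bounded ratio, and indeed by an arbitrary connected set of the same radial extent. For $\Gamma\subset\C$ let $N_\Gamma(T)$ be the number, possibly infinite, of $t\in[T,2T]$ with $\zeta(\half+it)\in\Gamma$.

\begin{Theorem}\label{Th1}
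There are absolute constants $C>1$, $c>0$ and $T_0$ with the following property. Let $\Gamma\subset\C$ be compact and connected, and suppose that
\begin{equation}\label{long}
r:=\min_{z\in\Gamma}|z|>0,\qquad \max_{z\in\Gamma}|z|\ge Cr .
\end{equation}
If $T\ge T_0$ and $|\log r|\le c\sqrt{\log T/\log\log T}$, then
$$
N_\Gamma(T)\gg\frac{T\log T}{\sqrt{\log\log T}}\exp\big(-3(\log r)^2\big),
$$
with an absolute implied constant.
\end{Theorem}

In a shorter range we obtain the Gaussian frequency. For a radial segment this is the order of magnitude which a local form of Selberg's theorem predicts.

\begin{Theorem}\label{Th2}
Let $A\ge1$ be fixed. With the same absolute constant $C$, uniformly for compact connected sets $\Gamma$ satisfying \eqref{long} and $|\log r|\le A\log\log T$, as $T\to\infty$,
$$
N_\Gamma(T)\gg_A\frac{T\log T}{\sqrt{\log\log T}}\exp\bigg(-\frac{(\log r)^2}{\log\log T}\bigg).
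$$
\end{Theorem}

A much simpler argument gives a companion result for the angular direction.

\begin{Theorem}\label{Th3}
The set $\cL$ contains a full straight line through the origin.
\end{Theorem}

Call a connected component of $\C\setminus\cL$ a \emph{hole}. Ramachandra's conjecture says that there are no holes. Our theorems show that, on the logarithmic scale, there are no large ones.

\begin{Corollary}\label{Cor1}
Every hole lies in an annulus $r\le|z|\le Cr$ with $r>0$, and on one side of a line through the origin. In particular, no hole is unbounded, and no hole has the origin on its boundary.
\end{Corollary}

Taking for $\Gamma$ the segment from $w$ to $Cw$, we can prescribe the argument of a value exactly and its modulus up to a constant.

\begin{Corollary}\label{Cor2}
Let $T\ge T_0$. For every complex $w\ne0$ with $|\log|w||\le c\sqrt{\log T/\log\log T}$ there is a $t\in[T,2T]$ such that $\zeta(\half+it)/w$ is real and
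$$
1\le\frac{\zeta(\half+it)}{w}\le C .
$$
\end{Corollary}

Thus each interval $[-Cr,-r]$ contains a value of $\zeta(\half+it)$ for arbitrarily large $t$. The range of $w$ extends, apart from the constant $c$, to the size \eqref{omega} and to its reciprocal. We also get the lower bound in a local limit theorem, in sectors which may be arbitrarily thin.

\begin{Corollary}\label{Cor3}
Let $A\ge1$ be fixed and $T$ large. Uniformly for $|\log r|\le A\log\log T$ and measurable $\Theta\subset[0,2\pi)$, the set of $t\in[T,2T]$ with $r\le|\zeta(\half+it)|\le Cr$ and $\arg\zeta(\half+it)\in\Theta$ modulo $2\pi$ has measure
$$
\gg_A\operatorname{meas}(\Theta)\,\frac{T}{\sqrt{\log\log T}}\exp\bigg(-\frac{(\log r)^2}{\log\log T}\bigg).
$$
\end{Corollary}

We do not prove Ramachandra's conjecture. It would follow if Corollary \ref{Cor2} held for every $C>1$, whereas our $C$ is large. The obstacle is that we can steer $p^{it}$ only for primes $p$ up to a small power of $T$. The remaining primes are controlled by a mean square bound alone.

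The proof constructs a non-negative weight on the generalized Gram points which confines the modulus of a long Euler product to a bounded multiplicative window and biases its argument. The weight also forces the product to be much smaller a bounded number of Gram points earlier and later. This yields an arc of the curve which leaves the disc $|z|\le r/2$, passes around a prescribed point of modulus $r$, and returns without reaching $|z|=Cr$. Such an arc must cut $\Gamma$.

Several ingredients are borrowed. Comparing signed and absolute moments at these points is the method of \cite{KS,KKS}, and tilting the measure is the resonance method \cite{Sound}. Truncated exponentials on blocks of primes come from Harper \cite{Harper} and from Radziwi\l\l\ and Soundararajan \cite{RS}. Twisted moments with weights that localize prime sums appear in the work of Arguin, Bourgade and Radziwi\l\l\ \cite{ABR} and of Arguin and Bailey \cite{AB}. Our Fourier analysis is of the mod-Gaussian type used in \cite{KN}.

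Section 2 collects three lemmas. In Section 3 we construct the weight. Section 4 contains the proofs of the theorems and the corollaries.

\section{Preliminaries}

Throughout, $T$ is large and $L=\log T$. We write
$$
\zeta(\half+it)=e^{-i\vartheta(t)}Z(t),
$$
where Hardy's function $Z(t)$ is real. For large $t$ we have $\vartheta'(t)=\half\log t+O(1)$ and $\vartheta''(t)>0$. Given a real $\phi$, let $t_1<\dots<t_N$ be the points of $[T,2T]$ at which $\vartheta(t)+\phi\in\pi\mathbb Z$. Their spacing is $\asymp1/L$, so $N\asymp TL$. The numbers
$$
x_n=e^{-i\phi}\zeta(\half+it_n)
$$
are real. All estimates will be uniform in $\phi$.

Let $X_p$, for $p$ prime, be independent random variables uniformly distributed on the unit circle, and extend $q\mapsto X_q$ multiplicatively to the positive rationals. A \emph{polynomial} is a finite sum $F=\sum_qf_qX_q$. We put
$$
F(t)=\sum_qf_q\,q^{-it},\qquad \|F\|=\sum_q|f_q| .
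$$
We say that $F$ has height at most $Y$ if $kl\le Y$ whenever $f_{k/l}\neq0$ and $(k,l)=1$. For a finite set $\cP$ of primes let
$$
\cZ(a)=\prod_{p\in\cP}\bigg(1-\frac{X_p}{p^{1/2+a}}\bigg)^{-1},\qquad
\cZ^*(b)=\prod_{p\in\cP}\bigg(1-\frac{\overline{X_p}}{p^{1/2+b}}\bigg)^{-1}.
$$

\begin{Lemma}\label{gram}
Let $F$ be a real-valued polynomial of height at most $T^{1/100}$ which involves only primes from $\cP$. Then
\begin{align*}
\sum_nF(t_n)&=N\,\E F+O(T^{4/5}\|F\|),\\
\sum_nF(t_n)x_n&=2N\Re\big(e^{-i\phi}\,\E[F\cZ(0)]\big)+O(T^{4/5}\|F\|).
\end{align*}
\end{Lemma}

\begin{proof}
Suppose that $0<|\log\rho|\le\frac23L$. As a function of $n$, the phase $t_n\log\rho/2\pi$ has the monotonic derivative $\log\rho/(2\vartheta'(t_n))$, of modulus at most $\frac34$. By the Kusmin--Landau inequality \cite[Theorem 2.1]{GK}, the sum of $\rho^{it_n}$ over any interval of indices is $O(L/|\log\rho|)$. For $\rho=l/(km)\ne1$ we have $|\log\rho|\ge1/(2l)$, so this bound is $O(lL)$. Taking $m=1$ gives the first formula.

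The approximate functional equation \cite[Theorem 4.15]{Tit} gives
$$
x_n=2\Re\Big(e^{-i\phi}\sum_{m\le\sqrt{t_n/2\pi}}m^{-1/2-it_n}\Big)+O(T^{-1/4}).
$$
Multiply by $F(t_n)$ and sum over $n$. The terms with $qm=1$ give the main term. The other terms contribute $O(T^{1/4+1/100}L\|F\|)$, and the error term contributes $O(T^{3/4}L\|F\|)$.
\end{proof}

We need the twisted second moment only in a weak form. Fix a smooth function $\Phi\ge0$, supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,3]$.

\begin{Lemma}\label{twist}
Let $H$ be fixed, $|a|,|b|\le H/L$, $(k,l)=1$ and $kl\le T^{1/100}$. Then
\begin{multline*}
\int\Phi\Big(\frac tT\Big)\zeta(\half+a+it)\zeta(\half+b-it)\Big(\frac lk\Big)^{it}dt\\
=\int\Phi\Big(\frac tT\Big)\bigg(\frac{\zeta(1+a+b)}{l^{1/2+a}k^{1/2+b}}+\Big(\frac t{2\pi}\Big)^{-a-b}\frac{\zeta(1-a-b)}{l^{1/2-b}k^{1/2-a}}\bigg)dt+O_H(T^{4/5}).
\end{multline*}
The singularity at $a+b=0$ is removable.
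\end{Lemma}

\noindent This is well known. It follows from Young \cite[Lemma 5]{Young} on moving the line of integration to the left. See Pratt and Robles \cite{PR} for a much stronger statement.

The last lemma says that truncated exponentials of a sum over large primes behave like exponentials of a Gaussian. Put $E_m(z)=\sum_{0\le k\le m}z^k/k!$.

\begin{Lemma}\label{block}
There is an absolute constant $B$ with the following property. Let $y\ge16$, let $\mathcal Q$ be a finite set of primes $p>y$ with $\sum_{p\in\mathcal Q}1/p\le2$, and put $P=\sum_{p\in\mathcal Q}X_p/\sqrt p$. Let $|\kappa|\le y^{1/10}$, $\lambda\ge1$, $d\ge0$, and let $m\ge d+B\kappa^2$ be an integer. Consider at most four linear forms
$$
U_\nu=\alpha_\nu P+\beta_\nu\overline P,\qquad |\alpha_\nu|,|\beta_\nu|\le|\kappa|+\lambda,
$$
and put $\alpha=\sum\alpha_\nu$, $\beta=\sum\beta_\nu$. Finally, let $|a_p|,|b_p|\le2$ and
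$$
G=\prod_{p\in\mathcal Q}\Big(1-\frac{a_pX_p}{\sqrt p}\Big)^{-1}\Big(1-\frac{b_p\overline{X_p}}{\sqrt p}\Big)^{-1}.
$$
Then, with an absolute implied constant,
$$
\E\Big[G\prod_\nu E_m(U_\nu)\Big]=\exp\bigg(\sum_{p\in\mathcal Q}\frac{(\alpha+a_p)(\beta+b_p)}p\bigg)\Big(1+O\big((e^{-d}+y^{-1/5})e^{B\lambda^2}\big)\Big).
$$
\end{Lemma}

\begin{proof}
Put $\Lambda=|\kappa|+\lambda$. The main term has modulus at least $e^{-O(\Lambda^2)}$. From $\E e^{\Re(zX_p)}\le e^{|z|^2/4}$ and $|P|\le|\Re P|+|\Im P|$ we get $\E e^{s|P|}\le4e^{s^2}$ for $s\ge0$. Also $\E|G|^2=\prod_{p\in\mathcal Q}(1+O(1/p))\ll1$. Hence
\begin{equation}\label{crude}
\E\big[|G|e^{24\Lambda|P|}\big]\le e^{O(\Lambda^2)}.
\end{equation}
We have $|E_m(z)|\le e^{|z|}$ and $|E_m(z)-e^z|\le e^{-m+3|z|}$. By \eqref{crude}, replacing each $E_m(U_\nu)$ by $e^{U_\nu}$ therefore causes a relative error $O(e^{-m+O(\Lambda^2)})$. This is $O(e^{-d+B\lambda^2})$ if $B$ is large.

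It remains to evaluate $\E[Ge^{\alpha P+\beta\overline P}]$. If $\lambda>y^{1/10}$, then $\Lambda\le2\lambda$ and $1\le y^{-1/5}\lambda^2$, so \eqref{crude} suffices. Otherwise $\Lambda\le2y^{1/10}$. The expectation is a product over $p$, and by Taylor expansion the factor at $p$ is
\begin{multline*}
\E\exp\bigg(\frac{(\alpha+a_p)X_p+(\beta+b_p)\overline{X_p}}{\sqrt p}+\frac{a_p^2X_p^2+b_p^2\overline{X_p}^{\,2}}{2p}+O(p^{-3/2})\bigg)\\
=\exp\bigg(\frac{(\alpha+a_p)(\beta+b_p)}p\bigg)\big(1+O(\Lambda^3p^{-3/2})\big).
\end{multline*}
Since $\sum_{p>y}\Lambda^3p^{-3/2}\ll y^{-1/5}$, the assertion follows.
\end{proof}

\section{The key proposition}

Let $D$ be a large integer, to be fixed below, and let $J=\lfloor\log L\rfloor$. The index $j$ will always run through $D\le j\le J-D$. Put
$$
y_j=\exp(e^{-j}L),\qquad\cP_j=\{p:y_{j+1}<p\le y_j\},\qquad V_j=\sum_{p\in\cP_j}\frac1p,
$$
and let $\cP=\bigcup\cP_j$ and $V=\sum V_j$. We have $\log y_{j+1}\ge e^{J-j-1}$. By Mertens' theorem,
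$$
V_j=1+O(e^{j-J})\in[\half,2],\qquad V=\log L+O(D).
$$
A sequence of real numbers $\kappa_j$ is \emph{admissible} if
\begin{equation}\label{adm}
|\kappa_j|\le y_{j+1}^{1/10}\quad\text{for all }j,\qquad\sum_j\kappa_j^2e^{-j}\le e^{-D}.
\end{equation}
To such a sequence we attach
$$
Q=\sum_j\kappa_j^2V_j,\qquad v(h)=\sum_j\kappa_j\sum_{p\in\cP_j}\frac{\cos(h\log p)}p,\qquad v=v(0).
$$
One should think of $v(h)$ as the value we prescribe for $\log|\zeta(\half+it_n+ih)|$. From \eqref{adm} and Cauchy's inequality,
\begin{equation}\label{sizes}
\sum_j|\kappa_j|e^{-j}\le1,\qquad Q\le2e^{-2D}L,\qquad|v(h)|\le\sqrt{QV}=o(L).
\end{equation}

\begin{Proposition}\label{Prop}
There are absolute positive constants $D$, $c_1$, $C_1$ such that, for large $T$, every real $\phi$ and every admissible sequence, there are weights $\omega_n\ge0$ with $\sum_n\omega_n=1$ and the following properties. First,
\begin{equation}\label{first}
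\sum_n\omega_nx_n\ge c_1e^v .
\end{equation}
Next, if $H\ge2$, $T\ge T_1(H)$, and $\delta,h$ are real with $|\delta|\le1/L$, $|h|\le H/L$, then
\begin{equation}\label{second}
\sum_n\omega_n|\zeta(\half+\delta+it_n+ih)|^2\le H^{C_1}e^{2v(h)}.
\end{equation}
Finally, if $\tau$ is real, $|\tau|\le\tau_0$ and $T\ge T_2(\tau_0)$, then
\begin{equation}\label{spread}
\sum_n\omega_n^2\ll_{\tau_0}\frac{\sqrt V}{TL}\exp(2Q-4\tau v+4\tau^2V).
\end{equation}
No constant depends on $\phi$ or on the sequence.
\end{Proposition}

\subsection{Construction of the weight}

Let $P_j=\sum_{p\in\cP_j}X_p/\sqrt p$ and $m_j=\lceil j+B\kappa_j^2\rceil$, and put
$$
M(\xi,\mu)=\prod_jE_{m_j}\big((\kappa_j+i\xi)\Re P_j+i\mu\Im P_j\big).
$$
With $g(\xi)=\exp(-\xi^6)$ we define
$$
R=e^{-Q}\sum_{\mu\in\{0,1\}}e^{-i\mu\phi}\int_\R g(\xi)e^{-i\xi v}M(\xi,\mu)\,d\xi,\qquad W=|R|^2,
$$
and $\omega_n=W(t_n)/\sum_{n'}W(t_{n'})$. The integral over $\xi$ localizes $\sum\Re P_j$ near $v$. The sum over $\mu$ biases $\sum\Im P_j$ towards $\phi$ modulo $2\pi$.

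The polynomial $R$ has height at most $\prod_jy_j^{m_j}$. This is at most $T^{1/1000}$ for large $D$, because
$$
\sum_jm_j\log y_j\le L\sum_{j}(j+1+B\kappa_j^2)e^{-j}\ll De^{-D}L .
$$

For real $\xi$ we have $\overline{M(\xi,\mu)}=M(-\xi,-\mu)$. Thus $\overline R$ is given by the same formula as $R$, with $\mu\in\{0,-1\}$. Since $M$ is a polynomial in $\xi$ and $g(\xi+i\tau)\ll_\tau\exp(-\xi^6/2)$, the lines of integration may be moved. For $k\in\{1,2\}$ and any real $\tau$ we obtain
\begin{equation}\label{Wk}
W^k=e^{2k(\tau v-Q)}\sum_{\mu_1,\dots,\mu_{2k}}e^{-i\mu\phi}\int_{\R^{2k}}e^{-i\xi v}\prod_{\nu=1}^{2k}g(\xi_\nu+i\tau)M(\xi_\nu+i\tau,\mu_\nu)\,d\xi_\nu .
\end{equation}
Here $\mu_\nu\in\{0,1\}$ for odd $\nu$ and $\mu_\nu\in\{0,-1\}$ for even $\nu$, and from now on
$$
\xi=\sum_\nu\xi_\nu,\qquad\mu=\sum_\nu\mu_\nu,\qquad\lambda=1+|\tau|+\sum_\nu|\xi_\nu| .
$$
In the $j$th block the arguments of the $2k$ truncated exponentials add up to $\alpha^{(j)}P_j+\beta^{(j)}\overline{P_j}$, where
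$$
\alpha^{(j)}=k(\kappa_j-\tau)+\frac{i\xi+\mu}2,\qquad\beta^{(j)}=k(\kappa_j-\tau)+\frac{i\xi-\mu}2 .
$$
Let $G$ be a product as in Lemma \ref{block}, but over all $p\in\cP$. We claim that
\begin{multline}\label{modG}
\E\Big[G\prod_\nu M(\xi_\nu+i\tau,\mu_\nu)\Big]\\
=\exp\bigg(\sum_j\sum_{p\in\cP_j}\frac{(\alpha^{(j)}+a_p)(\beta^{(j)}+b_p)}p\bigg)\Big(1+O\big(e^{-D+O(\lambda^4)}\big)\Big),
\end{multline}
with implied constants independent of $D$. Indeed, the blocks are independent, and we apply Lemma \ref{block} to each with $d=j$ and $y=y_{j+1}$. Since $y_{j+1}^{-1/5}\ll e^{j-J}$, the relative errors $\varepsilon_j$ satisfy $|\varepsilon_j|\le Ke^{-\min(j,J-j)}$ with $K=e^{O(\lambda^2)}$. Therefore
$$
\Big|\prod_j(1+\varepsilon_j)-1\Big|\le\sum_j|\varepsilon_j|\cdot\prod_{d\ge0}(1+Ke^{-d})^2\ll Ke^{-D}e^{O(\lambda^4)},
$$
which proves \eqref{modG}.

The function $g$ was chosen to absorb this error. Taking $\xi$ as one of the variables of integration, we see that
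\begin{equation}\label{abs}
\int_{\R^{2k}}e^{-\xi^2V/8+O(\lambda^4)}\prod_\nu|g(\xi_\nu+i\tau)|\,d\xi_\nu\ll_{\tau_0}V^{-1/2}\qquad(|\tau|\le\tau_0).
\end{equation}
We shall also use the identity
\begin{equation}\label{ident}
\sum_j\Big(\kappa_j+\frac{i\xi+\mu}2\Big)\Big(\kappa_j+\frac{i\xi-\mu}2\Big)V_j=Q+i\xi v-\frac{(\xi^2+\mu^2)V}4 .
\end{equation}

\subsection{Proof of Proposition \ref{Prop}}

\subsubsection{Proof of \eqref{first}}

Take $k=1$, $\tau=0$ and $G=1$. By \eqref{Wk}, \eqref{modG} and \eqref{ident},
$$
\E W=e^{-Q}\sum_{\mu_1,\mu_2}e^{-i\mu\phi}\iint g(\xi_1)g(\xi_2)e^{-(\xi^2+\mu^2)V/4}\big(1+O(e^{-D+O(\lambda^4)})\big)d\xi_1d\xi_2 .
$$
As $V\to\infty$, only the two pairs with $\mu=0$ matter, and the integral concentrates on the line $\xi_2=-\xi_1$. Using \eqref{abs} for the error, we find
\begin{equation}\label{EW}
\E W=e^{-Q}\sqrt{\frac{4\pi}V}\bigg(2\int_\R g(u)^2du+O(e^{-D})+o(1)\bigg).
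\end{equation}

Now take $k=1$, $\tau=\half$ and $G=\cZ(0)$, so that $a_p=1$ and $b_p=0$. The exponent in \eqref{modG} is then \eqref{ident} with $\mu+1$ in place of $\mu$. Only the pair $(\mu_1,\mu_2)=(0,-1)$ matters. Since $g(-u+\frac i2)=\overline{g(u+\frac i2)}$, we get
\begin{equation}\label{EWZ}
\E[W\cZ(0)]=e^{i\phi}e^{v-Q}\sqrt{\frac{4\pi}V}\bigg(\int_\R|g(u+\tfrac i2)|^2du+O(e^{-D})+o(1)\bigg).
\end{equation}
We now fix $D$, so large that each term $O(e^{-D})$ in \eqref{EW} and \eqref{EWZ} is less than half of the integral preceding it.

In particular $\E|R|^2\le1$. As $R$ has at most $T^{1/500}$ terms, Parseval's identity gives $\|R\|\le T^{1/1000}$. So $W$ and $W^2$ have height and norm at most $T^{1/250}$, and all errors arising from Lemmas \ref{gram} and \ref{twist} will be $O(T^{9/10})$. By \eqref{sizes}, all main terms and upper bounds with which we compare them exceed $T^{99/100}$. These errors are therefore negligible. Lemma \ref{gram} now gives
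\begin{equation}\label{mass}
\sum_nW(t_n)\asymp\frac{TLe^{-Q}}{\sqrt V},\qquad\sum_nW(t_n)x_n\gg\frac{TLe^{v-Q}}{\sqrt V},
\end{equation}
and \eqref{first} follows.

\subsubsection{Proof of \eqref{second}}

We first show that
\begin{equation}\label{EWZZ}
\E[W\cZ(a)\cZ^*(b)]\ll H^{O(1)}\frac{e^{2v(h)-Q}}{\sqrt V}\qquad\text{if }\ |a-ih|,\,|b+ih|\le\frac4L .
\end{equation}
Take $k=1$, $\tau=1$, $a_p=p^{-a}=1+A_p$ and $b_p=p^{-b}=1+B_p$. Then $|a_p|,|b_p|\le2$. The exponent in \eqref{modG} equals \eqref{ident} plus
\begin{equation}\label{extra}
\sum_j\sum_{p\in\cP_j}\frac1p\Big(\kappa_j(A_p+B_p)+\frac{i\xi-\mu}2A_p+\frac{i\xi+\mu}2B_p+A_pB_p\Big).
\end{equation}
For $p\in\cP_j$ we have
$$
\Re(A_p+B_p)=2\cos(h\log p)-2+O(e^{-j}),\qquad A_p,B_p\ll\min(1,He^{-j}).
$$
In view of \eqref{sizes}, the real part of \eqref{extra} is
$$
2v(h)-2v+O\big((1+|\xi|)\log H\big).
$$
Once $V\ge\log H$, the last term is at most $\xi^2V/8+O(\log H)$. Now \eqref{EWZZ} follows from \eqref{Wk}, \eqref{modG} and \eqref{abs}.

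Next we pass to the zeta-function. If $k$ and $l$ are coprime and composed of primes from $\cP$, then
$$
\E[X_{k/l}\cZ(a)\cZ^*(b)]=\frac1{l^{1/2+a}k^{1/2+b}}\prod_{p\in\cP}(1-p^{-1-a-b})^{-1}.
$$
Hence, by Lemma \ref{twist}, the integral of $\Phi(t/T)W(t)\zeta(\half+a+it)\zeta(\half+b-it)$ equals, up to a negligible error,
\begin{equation}\label{bracket}
\int\Phi\Big(\frac tT\Big)\Big(\Psi(a,b)+\Big(\frac t{2\pi}\Big)^{-a-b}\Psi(-b,-a)\Big)dt,
\end{equation}
where
$$
\Psi(a,b)=\zeta(1+a+b)\prod_{p\in\cP}(1-p^{-1-a-b})\cdot\E[W\cZ(a)\cZ^*(b)].
$$
Let $a=\delta+ih$. The expression \eqref{bracket} is holomorphic in $b$ on the disc $|a+b|\le3/L$, which contains $\overline a$. On the boundary of this disc $\zeta(1\pm(a+b))\ll L$, the products over $\cP$ are $\ll e^{-V}\ll1/L$, and \eqref{EWZZ} applies to both $(a,b)$ and $(-b,-a)$. By the maximum principle,
\begin{equation}\label{cont}
\int_{T/2}^{3T}W(t)|\zeta(\half+a+it)|^2dt\ll H^{O(1)}\frac{Te^{2v(h)-Q}}{\sqrt V}.
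\end{equation}

It remains to replace the integral by a sum. Put
$$
f(t)=R(t)\sum_{m\le4T}m^{-1/2-a-it}.
$$
On $[T/2,3T]$ the sum over $m$ is $\zeta(\half+a+it)+O(T^{-1/2})$, by \cite[Theorem 4.11]{Tit}. Moreover $|f|\le T$ on $\R$, and the frequencies of $f$ lie in $[-2L,2L]$. Fix a Schwartz function $\psi$ with $\int\psi(x)e^{-iux}dx=1$ for $|u|\le2$. Then $f(t)=L\int f(u)\psi(L(t-u))du$. Cauchy's inequality and the spacing of the $t_n$ give
$$
\sum_n|f(t_n)|^2\ll L\int_\R|f(u)|^2\sum_n|\psi(L(t_n-u))|\,du\ll L\int_{T/2}^{3T}|f(u)|^2du+1 .
$$
Together with \eqref{cont} and \eqref{mass} this proves \eqref{second}. The implied constant is absorbed in $H^{C_1}$, since $H\ge2$.

\subsubsection{Proof of \eqref{spread}}

Take $k=2$ and $G=1$. The exponent in \eqref{modG} has real part
$$
4\sum_j(\kappa_j-\tau)^2V_j-\frac{(\xi^2+\mu^2)V}4\le4Q-8\tau v+4\tau^2V-\frac{\xi^2V}4 .
$$
By \eqref{Wk} and \eqref{abs}, $\E W^2\ll_{\tau_0}V^{-1/2}\exp(-4\tau v+4\tau^2V)$. Apply Lemma \ref{gram} to $W^2$ and divide by the square of the first sum in \eqref{mass}. This completes the proof of the proposition. \qed

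\section{The holes of the curve}

\subsection{Arcs around a given point}

Let $w=re^{i\phi}$ with $r>0$. Let $j_0\ge3D$ be an integer, to be chosen as an absolute constant, and put
$$
h_0=e^{j_0}/L,\qquad H=2e^{j_0}.
$$
We use admissible sequences with
\begin{equation}\label{shape}
\kappa_{j_0}=e^{j_0/4},\qquad\kappa_j=0\ \text{ for all other }j<2j_0,\qquad c_1e^v=2r .
\end{equation}
Suitable values of $\kappa_j$ for $j\ge2j_0$ will be given in the next two subsections. Note that $\kappa_{j_0}^2e^{-j_0}\le\half e^{-D}$.

The block $j_0$ makes $v(h)$ drop at $h=\pm h_0$. For $p\in\cP_{j_0}$ we have $1/e<h_0\log p\le1$, so $1-\cos(h_0\log p)\ge\frac1{20}$. For $j\ge2j_0$, $p\in\cP_j$ and $|h|\le2h_0$ we have $1-\cos(h\log p)\le2e^{2j_0-2j}\le2e^{-j}$. By \eqref{sizes},
\begin{equation}\label{drop}
v(h)\le v+4\quad(|h|\le2h_0),\qquad v(\pm h_0)\le v+4-\tfrac1{40}e^{j_0/4}.
\end{equation}

Call an index $n$ \emph{good} if
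\begin{enumerate}
\item[(i)] $x_n\ge r$;
\item[(ii)] $|\zeta(\half+it_n\pm ih_0)|\le r/2$ for both signs;
\item[(iii)] $|\zeta(\half+it_n+ih)|<Cr$ for all $|h|\le h_0$.
\end{enumerate}

\begin{Lemma}\label{good}
There are absolute constants $j_0$ and $C$ such that the following holds for large $T$. Let $\Gamma$ be compact and connected, let it satisfy \eqref{long}, and let $|\tau|\le\tau_0$ with $\tau_0$ fixed. Then, for every admissible sequence satisfying \eqref{shape},
$$
N_\Gamma(T)\gg_{\tau_0}\frac{TL}{\sqrt V}\exp(-2Q+4\tau v-4\tau^2V).
$$
\end{Lemma}

\begin{proof}
Let $w=re^{i\phi}$ be a point of $\Gamma$ of least modulus, and take the weights from Proposition \ref{Prop}. We first show that the good indices have total weight $\gg1$.

Put $\eta=c_1^2\,2^{-C_1-4}$. By \eqref{first} we have $\sum\omega_nx_n\ge2r$, and hence $\sum_{x_n\ge r}\omega_nx_n\ge r$. By \eqref{second}, with $2$ in place of $H$, we have $\sum\omega_nx_n^2\le2^{C_1}e^{2v}$. Cauchy's inequality shows that the indices satisfying (i) have weight at least $4\eta$. Observe that $\eta$ does not depend on $j_0$.

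By \eqref{second} and \eqref{drop}, the indices violating (ii) have weight at most
$$
32c_1^{-2}(2e^{j_0})^{C_1}\exp\big(8-\tfrac1{20}e^{j_0/4}\big).
$$
We fix $j_0$ so that this is at most $\eta$.

The mean value inequality on discs of radius $1/L$ gives
$$
\max_{|h|\le h_0}|\zeta(\half+it_n+ih)|^2\le\frac{L^2}\pi\int_{-1/L}^{1/L}\int_{-2h_0}^{2h_0}|\zeta(\half+\delta+it_n+ih)|^2\,dh\,d\delta .
$$
By \eqref{second} and \eqref{drop}, the weighted mean of the right-hand side is $O(H^{C_1+1}r^2)$. So we can fix $C$ such that the indices violating (iii) have weight at most $\eta$.

The good indices thus have weight at least $2\eta$. By Cauchy's inequality and \eqref{spread}, their number is at least
\begin{equation}\label{count}
\frac{4\eta^2}{\sum_n\omega_n^2}\gg_{\tau_0}\frac{TL}{\sqrt V}\exp(-2Q+4\tau v-4\tau^2V).
\end{equation}

We claim that for good $n$ the arc $\zeta(\half+it)$, $|t-t_n|\le h_0$, meets $\Gamma$. Suppose not, and close the arc by the chord between its endpoints. By (ii), the chord lies in the disc $|z|\le r/2$. We obtain a closed curve $\gamma$ disjoint from $\Gamma$, and its winding number is constant on the connected set $\Gamma$. By (iii), $\gamma$ lies in the disc $|z|<Cr$, while $\Gamma$ has a point outside this disc. So the winding number is zero on $\Gamma$.

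On the other hand, the winding number about $w$ is the signed number of crossings of $\gamma$ with the half-line $\{uw:u>1\}$. The chord does not meet this half-line. Wherever $\zeta(\half+it)\neq0$, its argument has derivative $-\vartheta'(t)<0$. Hence every meeting of the arc with the half-line is a transversal crossing in the clockwise direction. By (i), and because $w\notin\gamma$, there is such a crossing at $t=t_n$. So the winding number about $w$ is negative, a contradiction.

Each $t$ lies in $O(1)$ of the intervals $[t_n-h_0,t_n+h_0]$, and only $O(1)$ of them are not contained in $[T,2T]$. Since the right-hand side of \eqref{count} tends to infinity by \eqref{sizes}, the lemma follows.
\end{proof}

The last condition in \eqref{shape} now reads
\begin{equation}\label{target}
\sum_{j\ge2j_0}\kappa_jV_j=v',\qquad\text{where }\ v'=\log\frac{2r}{c_1}-e^{j_0/4}V_{j_0}=\log r+O(1).
\end{equation}

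\subsection{Proof of Theorem \ref{Th1}}

Choose $j_1$ with $10\log L\le\log y_{j_1+1}<10e\log L$. For large $T$ we have $2j_0\le j_1\le J-D$, $V_{j_1}=1+o(1)$ and $e^{-j_1}\le75(\log L)/L$. Put $\kappa_{j_1}=v'/V_{j_1}$, and $\kappa_j=0$ for the other $j\ge2j_0$. Then \eqref{target} holds. If $c$ is small enough and $T$ is large, then
$$
|\kappa_{j_1}|\le L\le y_{j_1+1}^{1/10},\qquad\kappa_{j_1}^2e^{-j_1}\le\half e^{-D},
$$
so the sequence is admissible. Moreover $Q\le\frac32(\log r)^2+O(1)$. Lemma \ref{good} with $\tau=0$ gives the theorem. \qed

\subsection{Proof of Theorem \ref{Th2}}

This time we spread the tilt over almost all blocks. Let $j_2\ge2j_0$ be large in terms of $A$, and put
$$
V'=\sum_{j_2\le j\le J-j_2}V_j=\log L+O_A(1).
$$
Take $\kappa_j=v'/V'$ for $j_2\le j\le J-j_2$, and $\kappa_j=0$ for the other $j\ge2j_0$. Then \eqref{target} holds. Since $|v'/V'|\le2A$ for large $T$, the sequence is admissible if $j_2$ is large enough. Both $Q$ and $v^2/V$ equal $(\log r)^2/\log L+O_A(1)$. We apply Lemma \ref{good} with $\tau=v/(2V)=O(A)$, for which
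$$
-2Q+4\tau v-4\tau^2V=-2Q+\frac{v^2}V=-\frac{(\log r)^2}{\log L}+O_A(1).
$$
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{Th3}}

We detect a sign change of $Z(t)$ by a negative correlation, an idea of Atkinson \cite{Atk}, and then use compactness. Let $\Phi_0=\int\Phi$. For $a,b\ll1/L$, Lemma \ref{twist} with $k=l=1$ gives
\begin{equation}\label{ingham}
\int\Phi\Big(\frac tT\Big)\zeta(\half+a+it)\zeta(\half+b-it)\,dt=\Phi_0T\,\frac{1-T^{-a-b}}{a+b}+O(T).
\end{equation}
Put $S(t)=\max_{|a|\le10/L}|\zeta(\half+a+it)|$. Cauchy's formula on the circle $|a|=20/L$ and \eqref{ingham} show that $\int\Phi(t/T)S(t)^2dt\ll TL$.

Let $h=3\pi/L$. We have $\vartheta(t+h)-\vartheta(t)=hL/2+O(1/L)$. So \eqref{ingham} with $a=ih$ and $b=0$ yields
$$
\int\Phi\Big(\frac tT\Big)Z(t)Z(t+h)\,dt=\Phi_0TL\,\frac{\sin(hL/2)}{hL/2}+O(T)=-\frac{2\Phi_0}{3\pi}TL+O(T).
$$
Consequently there is an absolute $\varepsilon>0$ such that, for every large $T$, some $t_*\in[T/4,4T]$ satisfies
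$$
-Z(t_*)Z(t_*+h)\ge\varepsilon\big(S(t_*)^2+L\big).
$$
In particular $S(t_*)^2\ge\varepsilon L$. The functions
$$
f_T(z)=S(t_*)^{-1}e^{i\vartheta(t_*)+iz/2}\,\zeta(\half+it_*+iz/L)
$$
are holomorphic and uniformly bounded in $|z|<10$. For real $x$ in this disc, $f_T(x)=Z(t_*+x/L)/S(t_*)+o(1)$. Pass to a sequence of $T$ along which $f_T\to f$ locally uniformly and $e^{-i\vartheta(t_*)}\to e^{i\theta}$. Then $f$ is real on $(-10,10)$ and $f(0)f(3\pi)\le-\varepsilon$. So $f$ changes sign at an isolated zero $x_0\in(0,3\pi)$.

For each small fixed $\delta>0$, the two numbers $Z(t_*+(x_0\pm\delta)/L)$ tend to infinity with opposite signs. Given any real $u$, there are therefore points $x_T\to x_0$ with $Z(t_*+x_T/L)=u$. At these points the zeta-function tends to $ue^{i(\theta-x_0/2)}$. Hence $e^{i(\theta-x_0/2)}\R\subset\cL$. \qed

\subsection{Proof of the corollaries}

A hole is open and connected. By Theorem \ref{Th3} it lies on one side of a line through the origin. Suppose it contained points $z_1,z_2$ with $|z_2|\ge C|z_1|$, and join them by a path $\Gamma$ inside the hole. This path satisfies \eqref{long}. By Theorem \ref{Th1} it contains values $\zeta(\half+it)$ with $t$ arbitrarily large. Being compact, it meets $\cL$, which is impossible. This proves Corollary \ref{Cor1}.

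Corollary \ref{Cor2} is Theorem \ref{Th1} for the segment from $w$ to $Cw$.

Finally, let $\mathcal T$ be the set in Corollary \ref{Cor3}, and let $\Gamma_\phi$ be the segment from $re^{i\phi}$ to $Cre^{i\phi}$. Away from the zeros, the argument of $\zeta(\half+it)$ has derivative $-\vartheta'(t)$. A change of variables gives
$$
\int_\Theta N_{\Gamma_\phi}(T)\,d\phi=\int_{\mathcal T}\vartheta'(t)\,dt\le L\operatorname{meas}(\mathcal T),
$$
and Corollary \ref{Cor3} follows from Theorem \ref{Th2}. \qed

\end{document}
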